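\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{const}[proposition]{Construction}
\newtheorem*{convention}{Conventions}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ar}{\operatorname{ar}}
\newcommand{\sm}{\setminus}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\md}{\mathbf{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\title{Milnor invariants of all orders and surface systems}
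\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k\geq2$ we prove that two links have the same total Milnor invariant of length $2k-1$ if and only if they admit homeomorphic surface systems of depth $k$, and if and only if their exteriors are bordant over $B(\pi/\pi_k)$. The shorter Milnor invariants need not vanish. In the absence of torsion, these conditions hold exactly when the quotients $\pi/\pi_{2k-1}$ are isomorphic preserving meridians and longitudes. We show by example that this last equivalence can fail, and that it holds for all links in the limit $k\to\infty$. The main tool is that the graded group algebra of every link group has a strongly free presentation. In particular, the pro-$p$ completion of every link group has cohomological dimension at most two.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ and $L'$ be ordered, oriented links in $S^3$ with $n\geq2$ components. Denote their exteriors by $X_L$ and $X_{L'}$ and their groups by $\pi$ and $\pi'$. We write $G=G_1\supset G_2\supset\cdots$ for the lower central series of a group. An isomorphism $\pi'/\pi'_q\to\pi/\pi_q$ is \emph{peripheral} if, for suitable basings, it sends the meridian and the longitude of each component of $L'$ to those of the corresponding component of $L$.

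Davis, Nagel, Orson and Powell \cite{DNOP} refined the indeterminacy of Milnor's triple linking numbers \cite{Milnor}. They proved that the refined invariant decides whether two links have homeomorphic surface systems, whether their exteriors are bordant over $B\Z^n$, and whether there is a peripheral isomorphism $\pi'/\pi'_3\to\pi/\pi_3$. Our main result extends their theorem, which is the case $k=2$, to the whole lower central series. The terms in it are defined below.

\begin{theorem}\label{thm:main}
For every $k\geq2$ the following are equivalent:
\begin{enumerate}[(a)]
\item The links $L$ and $L'$ admit homeomorphic surface systems of depth $k$.
\item The total Milnor invariants $\mu_{2k-1}(L)$ and $\mu_{2k-1}(L')$ are equal.
\item The exteriors $X_L$ and $X_{L'}$ are bordant rel.\ boundary over $B(\pi/\pi_k)$.
\end{enumerate}
Each of them implies:
\begin{enumerate}[(a)]\setcounter{enumi}{3}
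\item There is a peripheral isomorphism $\pi'/\pi'_{2k-1}\to\pi/\pi_{2k-1}$.
\end{enumerate}
All four conditions are equivalent if $H_3(\pi/\pi_k)$ is torsion-free, or if $\pi_j/\pi_{j+1}$ is torsion-free for all $j\leq2k-2$.
\end{theorem}

The first hypothesis always holds for $k=2$. More generally it holds when the Milnor invariants of length less than $k$ vanish \cite{IO}. The second holds for every $k$ when the linking diagram of $L$ is connected modulo every prime \cite{Anick87,Labute90}, for instance when all linking numbers are $\pm1$.

One would like to omit the torsion hypothesis. This is impossible.

\begin{theorem}\label{thm:example}
There are $2$--component links that satisfy \textup{(d)} for $k=5$, but none of \textup{(a)}, \textup{(b)} and \textup{(c)}.
\end{theorem}

However, the information that is lost can always be recovered further down the series.

\begin{theorem}\label{thm:limit}
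For every link $L$ and every $k\geq2$ there is an integer $q$ with the following property: if there is a peripheral isomorphism $\pi'/\pi'_q\to\pi/\pi_q$, then $L$ and $L'$ satisfy \textup{(a)}, \textup{(b)} and \textup{(c)}. Hence, for arbitrary links, if one of the four conditions holds for all $k$, then so do the other three.
\end{theorem}

We do not know whether (d) can fail to imply (c) for $k=3$ or $4$, or when the only torsion is odd. We give no bound on $q$ in the presence of torsion.

\subsection{Surface systems of depth \texorpdfstring{$k$}{k}}

Every loop that misses a set of Seifert surfaces for the components of $L$ lies in $\pi_2$. Accordingly, a \emph{surface system of depth $k$} for $L$ is a compact connected $2$--dimensional polyhedron $\Sigma\subset S^3$ that contains a Seifert surface for each component, and such that every loop in $S^3\sm\Sigma$ lies in $\pi_k$. Two systems $\Sigma$ and $\Sigma'$ are \emph{homeomorphic} if some orientation-preserving PL homeomorphism of their regular neighbourhoods takes $\Sigma$ to $\Sigma'$ and $L$ to $L'$.

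\subsection{The total Milnor invariant}

Let $F$ be the free group on $x_1,\dots,x_n$. The longitudes of a string link form a tuple in $(F/F_q)^n$, which records its Milnor invariants of length at most $q$. Let $\mathcal{M}_q$ be the set of tuples that arise, modulo the equivalence relation generated by identifying the tuples of string links with isotopic closures. The \emph{total Milnor invariant} $\mu_q(L)\in\mathcal{M}_q$ is the class of any string link with closure $L$. This way of treating the indeterminacy is due to Habegger and Lin \cite{HL90,HL98}. For recent explicit refinements of particular Milnor invariants, see \cite{DP}.

\subsection{Bordism rel.\ boundary over \texorpdfstring{$B(\pi/\pi_k)$}{B(pi/pi k)}}

Glue the exteriors by matching meridians and longitudes, to get a closed manifold $M=-X_L\cup X_{L'}$. Condition (c) means that $M$ bounds a $4$--manifold $W$ with a map to $B(\pi/\pi_k)$, such that the map on $X_L$ is homotopic to the canonical one and the map on $X_{L'}$ induces an isomorphism $\pi'/\pi'_k\to\pi/\pi_k$. This is an equivalence relation, since bordisms can be stacked. For $k=2$, conditions (c) and (d) are those of \cite{DNOP}, so (a) and (b) are equivalent to their counterparts there.

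Cochran, Gerges and Orr \cite{CGO} related such bordisms to surgery for closed $3$--manifolds. The number $2k-1$ comes from the computation of $H_3(F/F_k)$ by Igusa and Orr \cite{IO}, which gives the equivalence of (b), (c) and (d) when $L$ is the unlink. For general links, Stees \cite{Stees}, building on Cha and Orr \cite{CO}, defined invariants that decide whether a peripheral isomorphism exists one step further down the series. Colombari \cite{Colombari} showed that nilpotent peripheral systems classify \emph{welded} links up to $w_q$--concordance.

\subsection{Lower central series quotients}

To pass from (d) to (c) we need a structure theorem for arbitrary link groups. Let $\gr\Bbbk\pi$ be the graded algebra associated with the powers of the augmentation ideal of $\Bbbk\pi$. Strongly free sets are recalled in Section~\ref{sec:free}.

\begin{theorem}\label{thm:mild}
Let $\pi$ be the group of any $n$--component link, and let $\Bbbk$ be $\Q$ or $\F_p$. Then $\gr\Bbbk\pi$ has a presentation with $n$ generators of degree one and a strongly free set of $s\leq n-1$ relations. Thus it has global dimension at most two. If the relations have degrees $m_1,\dots,m_s$, its Hilbert series is $(1-nt+t^{m_1}+\dots+t^{m_s})^{-1}$.
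\end{theorem}

\begin{corollary}\label{cor:cd}
For every link and every prime $p$, the pro-$p$ completion of $\pi$ has cohomological dimension at most two.
\end{corollary}

When the linking diagram is connected, all the $m_j$ equal $2$. That case is Murasugi's conjecture, in the forms proved by Massey and Traldi \cite{MT}, Anick \cite{Anick87} and Labute \cite{Labute90}; see \cite{HMM,BLS} for the pro-$p$ completion. The earlier results known to us all impose a condition of this kind on the link.

\subsection{Outline of the proof of Theorem~\ref{thm:main}}

Sections~\ref{sec:surfaces} and~\ref{sec:milnor} prove (a)$\iff$(c)$\iff$(b)$\implies$(d). They rely on the methods of \cite{CGO,DNOP,IO}. The additional point is that the surgery curves produced by a bordism can be slid deep into the lower central series of a string link exterior.

Sections~\ref{sec:free} and~\ref{sec:lcs} prove Theorem~\ref{thm:mild}. We group the components of $L$ into clusters, which merge as new relations appear. A duality identity shows that each word in the new relation of a cluster starts or ends in that cluster. For a suitable monomial order, this prevents the leading monomials from overlapping.

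Under (d), the class of $M$ in $H_3(\pi/\pi_k)$ lifts to $H_3(\pi/\pi_{2k-1})$. In Section~\ref{sec:fillings} we deduce from Theorem~\ref{thm:mild} that such classes are torsion, and we determine which primes can occur. This completes Theorem~\ref{thm:main} and gives Theorem~\ref{thm:limit}. Section~\ref{sec:example} proves Theorem~\ref{thm:example}.

\begin{convention}
Manifolds are compact and oriented, and longitudes are zero-framed. Homology is integral unless stated otherwise. We identify $\Omega_3(BG)$ with $H_3(G)$. In a group, $[a,b]=a^{-1}b^{-1}ab$. Ideals of power series rings are closed, and power series are compared coefficientwise.
\end{convention}

\section{Surface systems and surgery}\label{sec:surfaces}

The first lemma is the handle trading argument of \cite{CGO}; compare \cite[Section~4]{DNOP}.

\begin{lemma}\label{lem:surgery}
If \textup{(c)} holds, then $L'$ is the image of $L$ under integral surgery on a link $\gamma\subset X_L$ whose components lie in $\pi_k$ and whose dual curves lie in $\pi'_k$.
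\end{lemma}

\begin{proof}
Put $N=\pi/\pi_k$. Build the bordism from $X_L$ with handles of index $1$, $2$ and $3$, in that order. A $1$--handle changes a level $X$, whose group maps onto $N$, into $X\#(S^1\times S^2)$. By surjectivity, some circle runs once over the handle and is trivial in $N$. A $2$--handle attached along this circle cancels the $1$--handle, and the map to $BN$ extends over it. Turned upside down, this $2$--handle is a bordism over $BN$ with the same ends as the $1$--handle, so it can replace the $1$--handle.

Treat the $3$--handles in the same way, starting from $X_{L'}$. Only $2$--handles remain, and their attaching circles and dual circles are trivial in $N$.
\end{proof}

\begin{proposition}
Conditions \textup{(a)} and \textup{(c)} are equivalent.
\end{proposition}

\begin{proof}
Assume (c) and take $\gamma$ from Lemma~\ref{lem:surgery}. Its linking numbers with $L$ vanish, so the components of $L$ bound Seifert surfaces in the exterior of $\gamma$. Triangulate this exterior with the surfaces as subcomplexes, and let $\Sigma$ be the $2$--skeleton. Before the surgery, the complement of $\Sigma$ consists of open balls and open solid tori around $\gamma$. After the surgery it consists of open balls and open solid tori around the dual curves. So $\Sigma$ has depth $k$ for both links.

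Assume (a), and let $U$ be a regular neighbourhood of $\Sigma$. Since $U$ is connected, each complementary region of $U$ in $S^3$ has connected boundary. Collapse each region to a point in $X_L$, and call the result $Z$. It is obtained from $U\sm\nu L$ by coning off the components of $\partial U$, so $L'$ gives the same space.

The depth condition gives $\pi/\pi_k\cong\pi_1(Z)/\pi_1(Z)_k\cong\pi'/\pi'_k$. The identification preserves meridians, and it preserves longitudes because the zero framing can be read from $H_1(Z)$. We thus get maps $M\to Z\to B(\pi/\pi_k)$. Now $H_3(Z)\cong H_3(U\sm\nu L,\partial U)=0$, so $M$ bounds over $B(\pi/\pi_k)$.
\end{proof}

\section{Milnor numbers}\label{sec:milnor}

We recall some facts from \cite{HL90,HL98}. Let $\sigma$ be a string link with exterior $X_\sigma$ and closure $L$. By Stallings' theorem, the meridians at one end give a map $F\to\pi_1(X_\sigma)$ that is an isomorphism on all lower central series quotients. So the longitudes $\lambda_i$ lie in $\varprojlim F/F_q$. The meridians at the other end are $x_i'=\lambda_i^{-1}x_i\lambda_i$, and
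\begin{equation}\label{eq:product}
x_1'\cdots x_n'=x_1\cdots x_n.
\end{equation}
The exterior $X_L$ is obtained from $X_\sigma$ by attaching $2$--handles along standard curves in the boundary. This gives Milnor's presentation
\begin{equation}\label{eq:milnor}
\pi/\pi_q=\langle x_1,\dots,x_n\mid[x_1,\lambda_1],\dots,[x_n,\lambda_n],F_q\rangle.
\end{equation}

\begin{theorem}[Igusa--Orr]\label{thm:IO}
Let $\sigma$ and $\sigma'$ be string links whose longitudes agree in $F/F_k$, so that the closed manifold $-X_\sigma\cup X_{\sigma'}$ maps to $B(F/F_k)$. Its class in $H_3(F/F_k)$ vanishes if and only if the longitudes agree in $F/F_{2k-1}$.
\end{theorem}

This is the result of \cite{IO} applied to $\bar\sigma\sigma'$, where $\bar\sigma$ is the reflection of $\sigma$. Indeed, $-X_\sigma\cup X_{\sigma'}$ is the zero surgery on the closure of $\bar\sigma\sigma'$. See also \cite[Theorem~1.3]{Song}.

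\begin{proposition}\label{prop:string}
Condition \textup{(c)} holds if and only if $L$ and $L'$ are the closures of string links whose longitudes agree in $F/F_{2k-1}$. In that case there are a peripheral isomorphism $\psi\colon\pi'/\pi'_{2k-1}\to\pi/\pi_{2k-1}$ and a bordism as in \textup{(c)} whose map on $X_{L'}$ is induced by $\psi$.
\end{proposition}

\begin{proof}
Given such string links $\sigma$ and $\sigma'$, the presentation \eqref{eq:milnor} provides $\psi$. By Theorem~\ref{thm:IO}, the manifold $-X_\sigma\cup X_{\sigma'}$ bounds over $B(F/F_k)$, and hence over $B(\pi/\pi_k)$. The two link exteriors are obtained by adding the same $2$--handles to $X_\sigma$ and to $X_{\sigma'}$. Adding these handles times an interval to the null-bordism gives the required bordism.

Conversely, assume (c). Take $\gamma$ from Lemma~\ref{lem:surgery}, and any $\sigma$ with closure $L$. Put $\Gamma=\pi_1(X_\sigma)$. By general position we may isotope $\gamma$ into $X_\sigma$. The kernel of the epimorphism $\Gamma\to\pi$ is normally generated by the attaching circles of the $2$--handles. Sliding a component of $\gamma$ over one of these handles is an isotopy of $\gamma$ in $X_L$. By the choice of band, it can multiply the class of that component in $\Gamma$ by any conjugate of the attaching circle or of its inverse. Since $\Gamma_k$ maps onto $\pi_k$, we can arrange that every component of $\gamma$ lies in $\Gamma_k$.

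The surgery yields $S^3$ and does not touch the ball in which $\sigma$ is closed up. So the complementary region is again a ball, and it contains a string link $\sigma'$ with closure $L'$. The trace of the surgery on $X_\sigma$ maps to $B(\Gamma/\Gamma_k)=B(F/F_k)$. Therefore the longitudes of $\sigma$ and $\sigma'$ agree in $F/F_k$, and $-X_\sigma\cup X_{\sigma'}$ bounds over $B(F/F_k)$. Now apply Theorem~\ref{thm:IO}.
\end{proof}

Since (c) is an equivalence relation, this proves (b)$\iff$(c)$\implies$(d).

\section{Strongly free relations}\label{sec:free}

Let $\Bbbk$ be $\Q$ or $\F_p$, and let $R=\Bbbk\langle X_1,\dots,X_n\rangle$, with the $X_i$ primitive. Let $\bar\rho_1,\dots,\bar\rho_s\in R$ be homogeneous of degrees $m_j\geq2$, and let $A$ be the quotient by them. Write $\bar\rho_j=\sum_iX_i\,\partial_i\bar\rho_j$. There is an exact sequence of right $A$--modules
\begin{equation}\label{eq:resolution}
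A^s\xrightarrow{(\partial_i\bar\rho_j)}A^n\xrightarrow{(X_i)}A\to\Bbbk\to0.
\end{equation}
Following Anick \cite{Anick82}, the $\bar\rho_j$ are \emph{strongly free} if the first map is injective.

Put $P(t)=1-nt+\sum_jt^{m_j}$, and let $H_A$ be the Hilbert series of $A$. Then $H_AP-1$ is the Hilbert series of the kernel of the first map. So strong freeness is equivalent to $H_A=1/P$. Moreover, if $1/P\geq0$ then $H_A\geq1/P$.

Let $S$ be the completion of $R$, with augmentation ideal $\ff$. Order the multidegrees $\md\in\mathbb{N}^n$ first by total degree and then lexicographically. This defines ideals $S_{\succeq\md}$ and $S_{\succ\md}$. The \emph{leading form} of a series is its nonzero component of least multidegree. The next lemma is standard; compare \cite{Anick87}.

\begin{lemma}\label{lem:lift}
Let $\rho_1,\dots,\rho_s\in S$ generate the ideal $J$, and suppose that their leading forms $\bar\rho_j$ are strongly free. Then the leading form of each element of $J$ lies in the ideal $(\bar\rho_1,\dots,\bar\rho_s)$. The components of the $\rho_j$ of least total degree are also strongly free, and they present the $\ff$--adic graded algebra of $S/J$.
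\end{lemma}

\begin{proof}
Put $\Lambda=S/J$, with augmentation ideal $I$. Let $H$ be the Hilbert series of $\gr\Lambda$, and $H'$ that of $R$ modulo the components of least total degree. Then $H\leq H'\leq H_A=1/P$. The exact sequences
\[\textstyle\bigoplus_j\Lambda/I^{q-m_j}\to(\Lambda/I^{q-1})^n\to\Lambda/I^q\to\Bbbk\to0\]
give $HP/(1-t)\geq1/(1-t)$. Multiplying by $1/P\geq0$, we find $H=H'=H_A$. All the assertions follow.
\end{proof}

\subsection{Primitive elements in free products}

Partition $\{1,\dots,n\}$ into \emph{clusters}. For each cluster $C$, suppose we have a strongly free set of multihomogeneous Lie elements in the variables $X_i$, $i\in C$. Let $\mathfrak g_C$ be the Lie algebra they present. Put $A_C=U\mathfrak g_C$, with augmentation ideal $\bar A_C$. Let $\GG$ be the free product of the $\mathfrak g_C$, and let $A=U\GG$, which is the free product of the $A_C$. The union of the sets of relations is strongly free, because $H^{-1}-1$ is additive under free products.

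An element of $A$ \emph{starts in $C$} if it lies in $\bar A_CA$, and \emph{ends in $C$} if it lies in $A\bar A_C$. It is \emph{anchored at $C$} if it lies in $\bar A_CA+A\bar A_C$. We will use the following consequence of the Poincar\'e--Birkhoff--Witt (PBW) theorem, valid for any Lie algebra $\mathfrak l$ and subalgebra $\mathfrak h$:
\begin{equation}\label{eq:pbw}
\mathfrak l\cap(U\mathfrak l)\,\mathfrak h=\mathfrak h=\mathfrak l\cap\mathfrak h\,(U\mathfrak l).
\end{equation}

In characteristic $p$, the primitives of $A$ are spanned by the powers $h^{p^e}$, $e\geq0$, of the elements of a basis of $\GG$. The next lemma excludes the proper powers.

\begin{lemma}\label{lem:lie}
Let $\theta\in A\sm A_C$ be primitive, multihomogeneous and anchored at $C$. Then $\theta\in\GG$.
\end{lemma}

\begin{proof}
We may assume $\Bbbk=\F_p$. Let $\mathfrak k$ be the kernel of the projection $\GG\to\mathfrak g_C$, and let $\bar K$ be the augmentation ideal of $K=U\mathfrak k$. Then $\theta\in\bar K$. Write a dot for the adjoint action.

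By PBW, the map $K\to A/A\bar A_C$ is bijective. It turns the adjoint action of $A_C$ into left multiplication. Hence $\bar K$ is a free $A_C$--module, and so are its tensor powers. Since $\theta$ is anchored at $C$, we have $\theta=\sum_{i\in C}X_i\cdot y_i$ with $y_i\in\bar K$.

Let $\bar\Delta$ be the reduced coproduct, so that $\sum_iX_i\cdot\bar\Delta y_i=0$. Let $\bar\rho_j$ range over the relations of $A_C$. Tensoring the resolution \eqref{eq:resolution} for $A_C$ with $\bar K^{\otimes2}$, we obtain unique $\xi_j\in\bar K^{\otimes2}$ such that
\[\textstyle\bar\Delta y_i=\sum_j\partial_i\bar\rho_j\cdot\xi_j.\]
The flip and the cobar differential are $A_C$--linear. By uniqueness, each $\xi_j$ is therefore a symmetric $2$--cocycle.

As a coalgebra, $K$ is the polynomial algebra on a basis of $\mathfrak k$. Lazard's description of symmetric cocycles \cite{Lazard} (see also \cite[II, \S3]{DG}) says that these are spanned by the coboundaries $\bar\Delta g$ and the cocycles
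\[\beta(h,l)=\sum_{0<a<l}\tfrac1p\tbinom la\,h^a\otimes h^{l-a},\]
where $h$ is a basis element and $l>1$ is a power of $p$.

We claim that for each such cocycle $\xi$ and each relation $\bar\rho$ of $A_C$ there are $z_i\in A$ with $\bar\Delta z_i=\partial_i\bar\rho\cdot\xi$ and $\sum_iX_i\cdot z_i\in\GG$. For $\xi=\bar\Delta g$ take $z_i=\partial_i\bar\rho\cdot g$; the sum is then zero.

For $\xi=\beta(h,l)$, lift $h$ and $\bar\rho$ to Lie elements of $\Z\langle X_1,\dots,X_n\rangle$. For any Lie element $y$ we have $[y,h^l]=-\ad_h^l(y)+pz$, with $z$ in the ideal generated by $y$. Since $\partial_i\bar\rho$ has positive degree, it follows that
\[\partial_i\bar\rho\cdot h^l=\ell_i+pz_i,\qquad[\bar\rho,h^l]=\ell+pz,\]
where $\ell_i$ and $\ell$ are Lie elements and $z\in(\bar\rho)$. The first equation gives $\bar\Delta z_i=\partial_i\bar\rho\cdot\beta(h,l)$. Together the two show that $p(\sum_iX_i\cdot z_i-z)$ is a Lie element. Hence so is $\sum_iX_i\cdot z_i-z$, as the free Lie ring is a direct summand of the free ring. Reducing to $A$ proves the claim.

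By linearity there are $z_i\in A$ such that each $y_i-z_i$ is primitive and $\sum_iX_i\cdot z_i\in\GG$. The bracket of $X_i$ with a primitive lies in $\GG$, because $[X_i,h^{p^e}]=-\ad_h^{p^e}X_i$. Thus $\theta\in\GG$.
\end{proof}

\subsection{Anchored relations}

\begin{proposition}\label{prop:anchored}
Suppose that the clusters are $C_1,\dots,C_c$, with $c\geq2$. Let $\theta_2,\dots,\theta_c\in\GG$ be nonzero elements of one multidegree, which involves every cluster. If each $\theta_a$ is anchored at $C_a$, then the relations of $A$, together with lifts of the $\theta_a$, are strongly free.
\end{proposition}

The proof combines Anick's idea of non-overlapping leading monomials \cite{Anick82} with a variant of the Lyndon bracketing \cite{Reutenauer}.

\begin{proof}
\emph{Step 1: prime patterns.} The \emph{pattern} of a word in the $X_i$ is the corresponding word in the letters $C_1,\dots,C_c$. The algebra $A$ is graded by patterns. Let $u$ be a pattern with $b(u)$ letters equal to $C_1$ and $b'(u)$ other letters. Its \emph{density} is $\delta(u)=b(u)/(b(u)+b'(u))$. Its \emph{area} $\ar(u)$ is the number of pairs consisting of a letter $C_1$ and a later letter different from $C_1$. Then
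\[\ar(uv)=\ar(u)+\ar(v)+b(u)b'(v).\]
In particular $\ar(uv)-\ar(vu)$ has the sign of $\delta(u)-\delta(v)$.

Call a pattern or a word \emph{prime} if each nonempty proper prefix has greater density than the whole. Every word is a product of primes of nondecreasing density: repeatedly remove the shortest prefix of least density.

For each prime word $w$ there is a Lie monomial $[w]$ equal to $w$ plus words of smaller area. For a letter, put $[w]=w$. Otherwise write $w=uv$, where $u$ is the shortest among the nonempty proper prefixes of least density. Then $u$ is prime and $\delta(u)>\delta(w)>\delta(v)$. Each nonempty proper prefix of $v$ has density at least $\delta(u)$, so $v$ is prime too. By induction, $[w]=[[u],[v]]$ has the required form.

\emph{Step 2: an order on monomials.} Choose an ordered multihomogeneous basis of each $\mathfrak g_C$. A \emph{syllable} is a nonconstant PBW monomial in one $A_C$. A \emph{monomial} is a product of syllables in which neighbours belong to different clusters. The monomials form a basis of $A$. They also form a monoid, namely the free product of the free commutative monoids on the chosen bases, and we write $*$ for its product.

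Order the syllables of $A_C$ by their number of factors and then lexicographically. This order is compatible with $*$, and a product $\alpha\alpha'$ of syllables of $A_C$ equals $\alpha*\alpha'$ plus smaller syllables.

The \emph{code} of a monomial is its pattern with the syllables inserted as extra entries. Each syllable goes just after the first letter of the next syllable, and the last syllable goes at the end. Compare monomials of equal multidegree first by area, and then by the first entry at which their codes differ. The two entries are either both clusters or both syllables of the same cluster and degree.

Multiplying two monomials on the same side by a third does not change the difference of their areas. It also preserves the first discrepancy in their codes, except that it may multiply two differing syllables by a common factor. So the order is compatible with $*$. Consequently, if $u$ is the largest monomial of $\theta$, then $v*u*v'$ is the largest monomial of $v\theta v'$.

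\emph{Step 3: the largest monomial of $\theta_a$.} By Step 1, for each monomial $v$ with prime pattern there is an element $[v]\in\GG$ of the same multidegree, equal to $v$ plus terms of smaller area. Decompose $\GG=\bigoplus_\delta\GG_\delta$ by density. Let $\mathfrak H_\delta\subset\GG_\delta$ be the subalgebra generated by the $[v]$ of density $\delta$. By induction on area, products of the $[v]$ of nondecreasing density span $A$. So $\mathfrak H_\delta=\GG_\delta$ by PBW.

Now let $\delta\in(0,1)$ be the density of the $\theta_a$, and let $\cP$ be the set of monomials with prime pattern of density $\delta$. Each member of $\cP$ starts in $C_1$ and ends in another cluster, so $\cP$ freely generates a subalgebra of $A$. Let $\cP_a\subset\cP$ consist of the members that end in $C_a$.

We have just seen that $\theta_a$ is a Lie polynomial in the $[v]$ with $v\in\cP$. The function $\ar-\frac12bb'$ is additive on patterns of density $\delta$. Hence the component $\hat\theta_a$ of $\theta_a$ of greatest area is a nonzero Lie polynomial in the alphabet $\cP$. All its monomials start in $C_1$. Since $\theta_a$ is anchored at $C_a$, they all end in $C_a$. By \eqref{eq:pbw}, applied to the free Lie algebra on $\cP$, the polynomial $\hat\theta_a$ involves only letters of $\cP_a$.

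No prime pattern is a proper prefix of another of the same density. So on words in $\cP$ of given area and multidegree, our order is lexicographic for a total order on $\cP$. The extreme word of a Lie polynomial is a Lyndon word \cite[Chapter~5]{Reutenauer}. Thus the largest monomial $u_a$ of $\theta_a$ is a word in $\cP_a$, no nonempty proper suffix of which is also a prefix. The alphabets $\cP_a$ are disjoint. Therefore, as words in $\cP$, no nonempty proper suffix of any $u_a$ is a prefix of any $u_{a'}$.

\emph{Step 4: counting.} An \emph{occurrence} in a monomial $w$ is a factorisation $w=v*u_a*v'$. It occupies an interval in the pattern of $w$, and by cancellation this interval determines it.

Suppose that the intervals of two distinct occurrences meet. Their intersection is a proper suffix of the first, so has density at most $\delta$. It is a proper prefix of the second, so has density at least $\delta$. Its density is therefore $\delta$, and it is a union of prime factors of both. It begins at an interior prime boundary of the first occurrence and ends at one of the second. Hence it consists of entire syllables of $w$. We obtain a word in $\cP$ that is a proper suffix of some $u_a$ and a prefix of some $u_{a'}$, contrary to Step 3.

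So distinct occurrences have disjoint intervals. They also use different syllables of $w$, because each starts in $C_1$ and ends outside $C_1$. Let $m$ be the total degree of the $\theta_a$. Then the monomials with $j$ marked occurrences have generating function $H_A\cdot((c-1)t^mH_A)^j$. By inclusion and exclusion, those with no occurrence have generating function
\[\bigl(H_A^{-1}+(c-1)t^m\bigr)^{-1}.\]
This is $1/P$ for the enlarged set of relations, and it has nonnegative coefficients. By Step 2, the monomials with no occurrence span $A/(\theta_2,\dots,\theta_c)$. The Hilbert series of this quotient is thus at most $1/P$, and so equals $1/P$.
\end{proof}

\section{Lower central series quotients}\label{sec:lcs}

Write $L$ as the closure of a string link, and use the Magnus expansion $x_i=1+X_i$. The completed group algebra of $\pi$ is $S/\rr$, where $\rr$ is generated by the $x_i'-x_i$. This is a Hopf ideal for the coproduct in which the $x_i$ are group-like. Put
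\[a_i=x_1'\cdots x_{i-1}',\qquad b_i=x_{i+1}\cdots x_n,\qquad r_i=a_i(x_i'-x_i)b_i.\]
The $r_i$ generate $\rr$, and $\sum_ir_i=0$ by \eqref{eq:product}. Let $\dd=\ff\rr+\rr\ff$. The following lemma is a form of Poincar\'e duality for $X_L$.

\begin{lemma}\label{lem:duality}
Let $C$ and $D$ be disjoint subsets of $\{1,\dots,n\}$. Let $\rho,\rho'\in S_{\succeq\md}$ be congruent modulo $\dd$ to $\sum_{i\in C}r_i$ and $\sum_{i\in D}r_i$ respectively. Add the terms of $\rho$ of multidegree $\md$ that end in $D$ to the terms of $\rho'$ of multidegree $\md$ that start in $C$. The result is the component of multidegree $\md$ of an element of $\dd\cap S_{\succeq\md}$.
\end{lemma}

\begin{proof}
Put $Y_i=a_i\lambda_i^{-1}X_i$ and $Z_i=X_ib_i$. Both have leading form $X_i$. Hence $\ff=\bigoplus_iY_iS=\bigoplus_jSZ_j$ and $\ff^2=\bigoplus_{i,j}Y_iSZ_j$. We have
\[r_i=Y_i(\lambda_i-1)b_i+a_i(\lambda_i^{-1}-1)Z_i\in Y_i\ff+\ff Z_i.\]
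Comparing components in $\sum_ir_i=0$, we find $E_{ij}\in Y_iSZ_j$ with $r_i=\sum_j(E_{ij}-E_{ji})$.

Write $\rho\equiv\sum_is_ir_i$ modulo $\rr\ff$, and $\rho'\equiv\sum_jr_jt_j$ modulo $\ff\rr$. Here we may take the constant terms of the $s_i$ and the $t_j$ to be the indicator functions of $C$ and $D$. Let $\Phi\colon\ff\to\ff$ be the left $S$--linear map with $\Phi(Z_j)=Z_jt_j$. Let $\Psi\colon\ff\to\ff$ be the right $S$--linear map with $\Psi(Y_i)=s_iY_i$.

Both maps preserve the filtration by multidegree. On leading forms, $\Phi$ selects the words that end in $D$, and $\Psi$ selects those that start in $C$. It remains to show that $\Phi(\rho)+\Psi(\rho')\in\dd$. Since $\Phi$ preserves $\rr\ff$ and $\Psi$ preserves $\ff\rr$, modulo $\dd$ we have
\[\Phi(\rho)+\Psi(\rho')\equiv\sum_{i,j}s_i(E_{ij}t_j-E_{ji}t_i)+\sum_{i,j}(s_jE_{ji}-s_iE_{ij})t_j=\sum_is_ir_it_i.\]
This lies in $\dd$, because for each $i$ one of $s_i$ and $t_i$ lies in $\ff$.
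\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mild}]
By induction on $\md$ we construct a partition into clusters, elements $\rho_1,\dots,\rho_s\in\rr$, and an element $\rho_C\in\rr$ for each cluster $C$, with these properties.
\begin{enumerate}[(i)]
\item There are $n-s$ clusters. Each leading form $\bar\rho_j$ is a Lie element of multidegree less than $\md$ in the variables of one cluster. The $\bar\rho_j$ belonging to each cluster are strongly free.
\item $\rho_C\in S_{\succeq\md}$, and $\rho_C\equiv\sum_{i\in C}r_i$ modulo $\dd$.
\item The $\rho_j$ and the $\rho_C$ span $\rr/\dd$, and so generate $\rr$.
\end{enumerate}
For the least $\md$ of total degree two, take $s=0$ and $\rho_{\{i\}}=r_i$.

Suppose that (i)--(iii) hold for $\md$. Let $J=(\rho_1,\dots,\rho_s)$, and define $A$ and $\GG$ from the $\bar\rho_j$ as in Section~\ref{sec:free}. By (ii) and (iii),
\[\rr\subset J+S_{\succeq\md}\qquad\text{and}\qquad\dd\subset J+S_{\succ\md}.\]
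Let $\theta_C\in A$ be the image of the component of $\rho_C$ of multidegree $\md$. Subtracting elements $u\rho_jv$ from $\rho_C$, we can replace this component by any other lift of $\theta_C$. Those elements lie in $\dd$, because $\bar\rho_j$ has smaller multidegree.

By Lemma~\ref{lem:lift} and the first inclusion, the leading forms of $\rr$ vanish in $A$ in multidegrees less than $\md$. The leading forms of $\rr$ span a Hopf ideal of $R$, so each $\theta_C$ is primitive. By Lemma~\ref{lem:lift} and the second inclusion, the component of multidegree $\md$ of any element of $\dd\cap S_{\succeq\md}$ vanishes in $A$. Hence $\sum_C\theta_C=0$. By Lemma~\ref{lem:duality}, for $C\neq D$ we also have
\begin{equation}\label{eq:flow}
(\text{the part of $\theta_C$ ending in $D$})=-(\text{the part of $\theta_D$ starting in $C$}).
\end{equation}
So each term of $\theta_C$ that does not end in $C$ starts in $C$. That is, $\theta_C$ is anchored at $C$. In particular $\theta_C=0$ unless $\md$ involves $C$.

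If all the $\theta_C$ vanish, adjust the $\rho_C$ to lie in $S_{\succ\md}$ and pass to the next multidegree.

Otherwise let $C_1,\dots,C_c$ be the clusters involved in $\md$. Since $\sum_C\theta_C=0$, we have $c\geq2$. By Lemma~\ref{lem:lie}, every $\theta_{C_a}$ lies in $\GG$. Choose $b$ with $\theta_{C_b}\neq0$, and let $a\neq b$. The element $\theta_{C_b}$ does not lie in the subalgebra generated by the clusters other than $C_a$. By \eqref{eq:pbw} it has a nonzero part starting in $C_a$, and so $\theta_{C_a}\neq0$ by \eqref{eq:flow}. Thus Proposition~\ref{prop:anchored} applies to $\theta_{C_2},\dots,\theta_{C_c}$ in the free product of the $A_{C_a}$.

Adjust $\rho_{C_2},\dots,\rho_{C_c}$ so that their leading forms are Lie elements, and add them to the list of the $\rho_j$. Merge $C_1,\dots,C_c$ into a single cluster $C$, and put $\rho_C=\sum_a\rho_{C_a}$. For this cluster and for each unmerged one, the component of multidegree $\md$ vanishes in $A$. So we can adjust these elements by $\dd$ to lie in $S_{\succ\md}$. This completes the inductive step.

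There are at most $n-1$ mergers, so eventually the list $\rho_1,\dots,\rho_s$ stops growing. Then $\rr\subset J+S_{\succeq\md}$ for every $\md$, and $\rr=J$. The theorem follows from Lemma~\ref{lem:lift}.
\end{proof}

\section{Fillings of link exteriors}\label{sec:fillings}

Fix $k\geq2$ and put $N=\pi/\pi_k$. For $q\geq k$, let $\mathcal I_q$ be the image of $H_3(\pi/\pi_q)\to H_3(N)$.

\begin{theorem}\label{thm:H3}
If $\pi_j/\pi_{j+1}$ has no $p$--torsion for $j\leq2k-2$, then $\mathcal I_{2k-1}\otimes\Z_{(p)}=0$. For every link, $\mathcal I_{2k-1}$ is finite, and $\mathcal I_q=0$ for all sufficiently large $q$.
\end{theorem}

For free groups this was proved in \cite{IO}. As there, we compare lower and upper bounds for weights in $H_3$.

For a group $G$ and a coefficient ring $\Lambda$, let $I$ be the augmentation ideal of $\Lambda G$. The normalised bar complex has $I^{\otimes j}$ in degree $j$ and computes $H_*(G;\Lambda)$. Give $I^{w_1}\otimes\dots\otimes I^{w_j}$ the weight $w_1+\dots+w_j$. Let $\cB^q(G;\Lambda)$ be the quotient of the bar complex by the chains of weight greater than $q$. When the $I^w/I^{w+1}$ are free $\Lambda$--modules, the associated graded complex is the bar complex of $\gr\Lambda G$. We use two further facts.

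First, let $G$ be finitely generated and nilpotent, and suppose that $\gr G=\bigoplus_jG_j/G_{j+1}$ has no $p$--torsion. Then
\begin{equation}\label{eq:quillen}
\gr\Z_{(p)}G\cong U(\gr G\otimes\Z_{(p)}).
\end{equation}
Indeed the right side is torsion-free and maps onto the left, and the map is a rational isomorphism by Quillen's theorem \cite{Quillen}.

Second, a finitely generated nilpotent group $G$ has the same cohomology with $\Z/p^e$ coefficients as its pro-$p$ completion; see \cite{Lorensen}. So every class in $H^3(G;\Z/p^e)$ comes from a finite $p$--group. The augmentation ideal of such a group is nilpotent modulo $p^e$. Therefore:
\begin{equation}\label{eq:good}
\text{each class in $H^3(G;\Z/p^e)$ has a cocycle that vanishes in large weights.}
\end{equation}

\begin{lemma}\label{lem:lower}
For all $q$ and $p$ we have $H_3(\cB^q(\pi/\pi_q;\F_p))=0$. If $\pi_j/\pi_{j+1}$ has no $p$--torsion for $j<q$, then also $H_3(\cB^q(\pi/\pi_q;\Z_{(p)}))=0$.
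\end{lemma}

\begin{proof}
In degrees at least two, $\cB^q(G;\Lambda)$ depends only on $\Lambda G/I^q$. This algebra is the same for $\pi$ and for $\pi/\pi_q$. By Theorem~\ref{thm:mild}, the bar complex of $\gr\F_p\pi$ has no third homology. The filtration of $\cB^q(\pi;\F_p)$ is finite, so the first claim follows.

Under the second hypothesis, \eqref{eq:quillen} shows that the chain groups over $\Z_{(p)}$ are finitely generated and free. So $H_3\otimes\F_p$ embeds in the third homology modulo $p$, and Nakayama's lemma applies.
\end{proof}

\begin{lemma}\label{lem:upper}
If $\gr N$ has no $p$--torsion, then $H_3(N;\Z_{(p)})\to H_3(\cB^{2k-1}(N;\Z_{(p)}))$ is injective.
\end{lemma}

\begin{proof}
The Lie algebra $\mathfrak n=\gr N\otimes\Z_{(p)}$ is generated in degree one and vanishes in degrees at least $k$. Consider a homogeneous Chevalley--Eilenberg chain $a\wedge b\wedge c$ in which $a$ has the least degree. Suppose $a=[x,a']$ with $x$ of degree one. The boundary of $x\wedge a'\wedge b\wedge c$ shows that the chain is homologous to a sum of chains each having a factor of smaller degree than $a$. By induction, every $3$--chain is homologous to a sum of chains with a factor of degree one. These have weight at most $1+2(k-1)$. So $H_3(\mathfrak n)$ vanishes in weights at least $2k$.

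By \eqref{eq:quillen}, the maps $H_3(\cB^w(N;\Z_{(p)}))\to H_3(\cB^{w-1}(N;\Z_{(p)}))$ are therefore injective for $w\geq2k$. On the other hand, a nonzero element of the finitely generated module $H_3(N;\Z_{(p)})$ is detected by a class in some $H^3(N;\Z/p^e)$. By \eqref{eq:good}, it has nonzero image in $H_3(\cB^w(N;\Z_{(p)}))$ for large $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:H3} and Corollary~\ref{cor:cd}]
Under the hypothesis on $p$, the composite
\[H_3(\pi/\pi_{2k-1};\Z_{(p)})\to H_3(N;\Z_{(p)})\hookrightarrow H_3(\cB^{2k-1}(N;\Z_{(p)}))\]
factors through a group that vanishes by Lemma~\ref{lem:lower}. This proves the first claim. Its hypothesis holds for almost all $p$, so $\mathcal I_{2k-1}$ is finite.

Now let $p$ be any prime. By \eqref{eq:good}, a class in $H^3(\pi/\pi_j;\F_p)$ comes from $\cB^q(\pi/\pi_j;\F_p)$ for some $q\geq j$. By Lemma~\ref{lem:lower}, it pulls back to zero on $\pi/\pi_q$. Thus $\varinjlim_qH^3(\pi/\pi_q;\F_p)=0$. This limit is the third cohomology of the pro-$p$ completion of $\pi$, which proves Corollary~\ref{cor:cd}.

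By the long exact coefficient sequence and induction on $e$, we get $\varinjlim_qH^3(\pi/\pi_q;\Z/p^e)=0$. Each of the finitely many nonzero elements of $\mathcal I_{2k-1}$ is detected by a class in some $H^3(N;\Z/p^e)$. It therefore lies outside $\mathcal I_q$ for large $q$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:limit}]
Suppose there is a peripheral isomorphism $\pi'/\pi'_q\to\pi/\pi_q$. The resulting maps from $X_L$ and $X_{L'}$ to $B(\pi/\pi_q)$ are homotopic on each boundary torus, so they can be glued to a map on $M$. The class of $M$ in $H_3(N)$ then lies in $\mathcal I_q$. Hence (c) holds if $\mathcal I_q=0$.

By Theorem~\ref{thm:H3}, this is the case for large $q$. It is also the case for $q=2k-1$ under either torsion hypothesis of Theorem~\ref{thm:main}. The other implications were proved in Sections~\ref{sec:surfaces} and~\ref{sec:milnor}.
\end{proof}

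\section{Links with isomorphic peripheral systems}\label{sec:example}

In this section $F$ is free on $x$ and $y$. Let $v_x$ and $v_y$ be elements of the free Lie ring, of the same degree at least two, with $[x,v_x]+[y,v_y]=0$. Any such pair occurs as the leading terms of the longitudes of a string link \cite{Orr,HL98}.

\begin{const}
Put $e(x,y)=[\ad_xy,\ad_x^2y]-[y,\ad_x^3y]$, so that $[x,e(x,y)]=-[y,\ad_x^4y]$. Choose string links $\omega$ and $\tau$ that realise the pairs
\[(\ad_y^2x,\ \ad_x^2y)\qquad\text{and}\qquad\bigl(\ad_y^4x+e(x,y),\ \ad_x^4y+e(y,x)\bigr).\]
Let $L$ be the closure of $\omega\omega\tau$. Let $u\in F_3$ and $v\in F_5$ represent the $y$--longitudes of $\omega$ and $\tau$. The Artin automorphism of $\omega$ is trivial on $F_3/F_6$, so
\begin{equation}\label{eq:longitude}
\lambda_y\equiv u^2v\pmod{F_6}.
\end{equation}
The analogous formula holds for $\lambda_x$. Put $w=[y,u]\in F_4$. Then $[y,\lambda_y]\equiv w^2$ modulo $F_6$, so $w^2\in\pi_6$.

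Represent $w$ by a knot $\gamma\subset X_L$. After changing crossings of $\gamma$ with itself, we may assume that it is unknotted in $S^3$. Let $L'\subset S^3$ be the image of $L$ under $1/2$ surgery on $\gamma$.
\end{const}

\begin{lemma}\label{lem:iso}
There is a peripheral isomorphism $\psi_0\colon\pi'/\pi'_9\to\pi/\pi_9$ that fixes $x$ and $y$ and sends the meridian $z$ of $\gamma$ into $\pi_6/\pi_9$.
\end{lemma}

\begin{proof}
Take Milnor's presentation for the ninth lower central series quotient of the group of $L\cup\gamma$. It has generators $x,y,z$, and longitude words $\Lambda_x,\Lambda_y,\Lambda_z$. Adding the relation $z=1$ gives $\pi/\pi_9$, and adding $z=\Lambda_z^{-2}$ gives $\pi'/\pi'_9$. Write $\lambda_x$, $\lambda_y$ and $w$ for the words obtained from $\Lambda_x$, $\Lambda_y$ and $\Lambda_z$ by setting $z=1$.

The Milnor invariants of $L\cup\gamma$ of length at most three vanish. Since $\gamma\in\pi_4$, cyclic symmetry \cite{Milnor} shows that so do those of length four in which $z$ occurs once. Hence, for $i=x,y$, the word $\lambda_i^{-1}\Lambda_i$ is a product of commutators involving $z$, each of which has length at least four or involves $z$ at least twice. Consequently, in any group $G$ and for $j\geq3$,
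\begin{equation}\label{eq:small}
z\in G_j\quad\text{implies}\quad\Lambda_i\equiv\lambda_i\pmod{G_{j+3}}\qquad(i=x,y).
\end{equation}

Because of the zero framing, $z$ has exponent sum zero in $\Lambda_z$. Let $G$ be a quotient of $\pi'/\pi'_9$ in which $w^2=1$. The relation $z=\Lambda_z^{-2}$ then gives $z\in[G,\langle\!\langle z\rangle\!\rangle]$, so $z=1$ in $G$ by nilpotence. Taking $G=\pi'/\pi'_4$ we get $z\in\pi'_4$. By \eqref{eq:small}, the relations of $\pi$ now hold in $\pi'/\pi'_6$. So $w^2=1$ there, and $z\in\pi'_6$. By \eqref{eq:small} again, $\Lambda_i=\lambda_i$ in $\pi'/\pi'_9$. We obtain an epimorphism $\pi/\pi_9\to\pi'/\pi'_9$ that preserves meridians and longitudes.

To construct its inverse, consider the self-map $z\mapsto\Lambda_z(x,y,z)^{-2}$ of $\pi_6/\pi_9$. It takes elements congruent modulo $\pi_j$ to elements congruent modulo $\pi_{j+1}$, so it has a fixed point $z_0$. By \eqref{eq:small}, the elements $x,y,z_0$ satisfy all the relations of $\pi'/\pi'_9$.
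\end{proof}

Let $D$ be the dihedral group of order $32$. Its subgroups $D_3$, $D_4$ and $D_5$ have orders $4$, $2$ and $1$, and $D_4$ is the centre. Send $x$ and $y$ to two reflections that generate $D$. Then $w$ goes to the central involution. The relation $[x,\lambda_x]$ follows from $[y,\lambda_y]$ by \eqref{eq:product}, so we obtain a homomorphism $f\colon\pi/\pi_5\to D$. We also write $f$ for its composition with the projections onto $\pi/\pi_5$.

\begin{lemma}\label{lem:rigid}
If $\alpha$ is a peripheral automorphism of $\pi/\pi_9$, then $f\alpha$ is conjugate to $f$.
\end{lemma}

\begin{proof}
After composing with an inner automorphism, $\alpha$ fixes $x$ and $\lambda_x$, and conjugates $y$ and $\lambda_y$ by some $g$. Write $g=y^ag'x^b$ with $g'\in F_2$. We may drop $y^a$, and remove $x^b$ by a further inner automorphism. So we may assume
\[g\equiv[x,y]^{c_0}[x,[x,y]]^{c_1}[y,[y,x]]^{c_2}\pmod{F_4}.\]
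We will show that $c_0=0$ and that $c_1$ is even. Exchanging the roles of $x$ and $y$ then shows that $c_2$ is even. It follows that $f(g)$ is central, and so $f\alpha=f$.

Let $K$ be the normal closure of $y$ in $F$. Identify $K/K_2$ with $\Z[t^{\pm1}]$, where $y$ corresponds to $1$ and $t$ is conjugation by $x$. Identify $K_2/K_3=\bigwedge^2(K/K_2)$ with the antisymmetric Laurent polynomials in $t_1$ and $t_2$, on which $t$ acts as $t_1t_2$. The Magnus expansion shows that $K_2\cap F_9$ maps into the ideal $(t_1-1,t_2-1)^7$.

Let $\Omega(t)$ and $P(t)$ be the classes of $\lambda_y$ and $g$ in $K/K_2$. Put $s=t-1$. Then $P(1)=0$. By \eqref{eq:longitude}, $\Omega=\pm2s^2+\cdots$ and the coefficient of $s^4$ in $\Omega$ is odd.

Lift $\alpha$ to the endomorphism $x\mapsto x$, $y\mapsto y[y,g]$ of $F$. The map $b\mapsto b^{-1}\alpha(b)$ induces a $\Z[t^{\pm1}]$--linear map $K/K_2\to K_2/K_3$ that takes $1$ to $1\wedge P$. The relations of $\pi$ give the submodule generated by $1\wedge\Omega$. So the equation $\alpha(\lambda_y)=\lambda_y[\lambda_y,g]$ in $\pi/\pi_9$ yields a Laurent polynomial $Q$ with
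\[\Omega(t_1t_2)\bigl(P(t_2)-P(t_1)\bigr)-\Omega(t_1)P(t_2)+\Omega(t_2)P(t_1)\equiv Q(t_1t_2)\bigl(\Omega(t_2)-\Omega(t_1)\bigr)\]
modulo $(t_1-1,t_2-1)^7$. This equation is linear in $(P,Q)$, and $(\Omega,\Omega)$ is a solution.

Choose $c\in\Q$ so that $P-c\Omega$ has no $s^2$ term. Suppose that the pair $(P-c\Omega,Q-c\Omega)$ has lowest term $(as^j,bs^j)\neq0$ with $j\leq4$. In degree $j+2$ the equation reads
\[a\bigl((s_1+s_2)^2(s_2^j-s_1^j)-s_1^2s_2^j+s_2^2s_1^j\bigr)=b(s_1+s_2)^j(s_2^2-s_1^2).\]
For $j=0$ and $j=2$ we have $a=0$, and hence $b=0$. For $j=1,3,4$, putting $(s_1,s_2)=(1,0)$ gives $a=b$. Putting $(s_1,s_2)=(1,2)$ then gives $2^{j+3}-5=3^{j+1}$, which is false for these $j$.

Therefore $P\equiv c\Omega$ modulo $s^5$. So $c_0=0$ and $c_1=\pm2c$. The coefficient of $s^4$ in $P$ is an integer, and it is an odd multiple of $c$. Hence $c\in\Z$, and $c_1$ is even.
\end{proof}

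\begin{proof}[Proof of Theorem~\ref{thm:example}]
By Lemma~\ref{lem:iso}, condition (d) holds for $k=5$.

Any peripheral isomorphism $\psi\colon\pi'/\pi'_9\to\pi/\pi_9$ lets us glue $f$ and $f\psi$ to a map $M\to BD$. Let $\Theta(\psi)\in H_3(D)$ be its class. A different choice of homotopies on the boundary tori changes this class by the classes of maps $T^3\to BD$ whose images contain a reflection. Such an image lies in a subgroup $(\Z/2)^2$. The map then factors through $T^2$, and its class is zero. So $\Theta(\psi)$ depends only on the conjugacy class of $f\psi$. By Lemma~\ref{lem:rigid}, applied to $\psi\psi_0^{-1}$, we get $\Theta(\psi)=\Theta(\psi_0)$ for all $\psi$.

The homomorphisms $f$ and $f\psi_0$ agree on the exterior of $L\cup\gamma$. The two copies of this exterior cancel, so $\Theta(\psi_0)$ is represented by the union of the two solid tori used to fill in $\gamma$. This union is $\mathbb{RP}^3$, and its fundamental group maps onto the centre $\langle f(w)\rangle$ of $D$.

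The first Pontryagin class of the standard representation $D\to O(2)$ restricts on the centre to the square of the Euler class. This square generates $H^4(\Z/2;\Z)$. For finite groups $H^4$ is naturally dual to $H_3$, so $H_3(\Z/2)\to H_3(D)$ is injective. Hence $\Theta(\psi_0)\neq0$.

If (c) held for $k=5$, Proposition~\ref{prop:string} would give some $\psi$ with $\Theta(\psi)=0$. So (c) fails, and with it (a) and (b).
\end{proof}

\end{document}
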